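\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation and Remarks}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Kb}{\overline K}
\newcommand{\ep}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cc}{\mathfrak c}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{On sums of two sets beyond the $3k-4$ theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $3k-4$ theorem describes the finite sets of integers $A,B$ with $|A|\ge|B|$ and $|A+B|\le|A|+2|B|-3-\delta$, where $\delta=1$ if the two sets are translates and $\delta=0$ otherwise. For $A=B$, G. Freiman conjectured a description of the next cases, and R. Jin proved it for large sets whose doubling is sufficiently close to $3$. This paper treats two arbitrary sets. If $|A+B|\le|A|+2|B|-2-\delta+g$ with $0\le g\le|B|/2-3$, then either the pair has a two-dimensional model, or $A$ and $B$ lie in progressions with a common difference and at most $|A|+|B|-\delta+2g$ and $2|B|-\delta+2g$ terms. The first bound is sharp. The result is derived from a theorem on pairs of linear series on a curve.
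\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $A$ and $B$ be finite nonempty sets of integers with $|A|\ge|B|$. We put $\delta=1$ if $B$ is a translate of $A$, and $\delta=0$ otherwise. Our goal is to bound the lengths of the shortest arithmetic progressions containing $A$ and $B$ in terms of $|A+B|$.

The basic result of this kind is Freiman's $3k-4$ theorem \cite{F}. Its version for distinct summands is due to Freiman, V. Lev and P. Smeliansky \cite{LS}, and Y. Stanchescu \cite{St}. We take the formulation from \cite{G}.

\begin{theorem}[Theorem 1.1 in \cite{G}]\label{thm:3k4}
If $|A+B|=|A|+|B|+r\le|A|+2|B|-3-\delta$, then $A$ and $B$ lie in arithmetic progressions with a common difference and at most $|A|+r+1$ and $|B|+r+1$ terms.
\end{theorem}

\noindent Unions of two distant progressions show that no such bound holds for larger sumsets. For equal summands, the following is known.

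\begin{theorem}[R. Jin, \cite{J}]\label{thm:jin}
There are constants $c>0$ and $k_0$ with the following property. If $|A|=k\ge k_0$ and $|A+A|=3k-3+g$ with $0\le g\le ck$, then $A$ lies in one progression with at most $2k-1+2g$ terms, or in two progressions with a common difference and at most $k+g$ terms in total.
\end{theorem}

\noindent Freiman's $3k-3+b$ conjecture predicts this conclusion for $g<k/3-2$ (see \cite{J}).

The two alternatives are distinguished by dimension. A \textit{homomorphism} of $(A,B)$ is a pair of maps $\alpha:A\to\Z$ and $\beta:B\to\Z$ such that $\alpha(x)+\beta(y)$ depends only on $x+y$. We call $(A,B)$ \textit{one-dimensional} if, for every homomorphism, $\alpha$ and $\beta$ are affine functions with the same slope. Otherwise the graphs of some $\alpha$ and $\beta$ form a model of $(A,B)$ in $\Z^2$ whose sumset is not contained in a line, and the theory of planar sumsets applies. So the question left by Theorem \ref{thm:3k4} is this.

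\begin{enumerate}
\item[] {\bf Problem.} How long can the sets of a one-dimensional pair be when $|A+B|$ exceeds $|A|+2|B|-3-\delta$?
\end{enumerate}

\noindent We know of no earlier answer for distinct summands, even in a range like that of Theorem \ref{thm:jin}. We prove the following.

\begin{theorem}\label{thm:main}
Let $(A,B)$ be one-dimensional, and let $g\ge0$ be an integer such that
\[
|A|\ge|B|\ge2g+6\quad\mbox{and}\quad|A+B|\le|A|+2|B|-2-\delta+g .
\]
Then there are arithmetic progressions $P_A\supset A$ and $P_B\supset B$ with a common difference such that
\[
|P_A|\le|A|+|B|-\delta+2g\quad\mbox{and}\quad|P_B|\le2|B|-\delta+2g .
\]
\end{theorem}

There is no restriction on the ratio $|A|/|B|$. The bound for $P_A$ is attained for all admissible values of $|A|>|B|$ and $g$, and also for $A=B$ (see Example \ref{ex:sharp}). For $A=B$ it is the bound $2k-1+2g$ of Freiman's conjecture, valid up to $|A+A|\le\frac72k-6$. A planar theorem of D. Grynkiewicz and O. Serra \cite{GS} removes the hypothesis on the dimension in the range of that conjecture.

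\begin{corollary}\label{cor:split}
Suppose that $|A|\ge|B|\ge11$ and
\[
|A+B|=|A|+2|B|-2-\delta+g<|A|+\tfrac73|B|-5,\qquad g\ge0 .
\]
Then either the conclusion of Theorem \ref{thm:main} holds, or there are partitions $A=A_1\cup A_2$ and $B=B_1\cup B_2$, with $A_1$, $B_1$ and $A_2\cup B_2$ nonempty, such that
\[
A_1+B_1,\qquad(A_1+B_2)\cup(A_2+B_1),\qquad A_2+B_2
\]
are pairwise disjoint.
\end{corollary}

The proof regards $A$ and $B$ as spaces of monomials on $\PP^1$ and restricts them to a generic hyperplane section. Lev and Smeliansky use the special section $t^{\max A-\min A}=1$ together with Kneser's theorem, and A. Couvreur and G. Z\'emor \cite{CZ} carried that method over to function fields. We need an inverse theorem in place of Kneser's. The generic section has the advantage that its Galois group is the full symmetric group, so every subspace defined over the ground field is in general position.

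Section 2 collects the consequences of this symmetry. In Section 3 we prove the inverse theorem: two subspaces with small product come from a curve of small genus (Theorem \ref{thm:curve}). The main tool is Dyson's transform, in the linear form of \cite{HLX} and \cite{MZ}, applied with multipliers that vanish on a fixed set of points.

In Section 4 we apply the inverse theorem to linear series on an arbitrary complex curve (Theorem \ref{thm:series}), and deduce Theorem \ref{thm:main} and Corollary \ref{cor:split}.

\begin{remark}
(1) For equal subspaces, Theorem \ref{thm:curve} is a statement of the type conjectured by D. Eisenbud and J. Harris in Castelnuovo theory \cite{H}. In that setting $g=0$ is Castelnuovo's lemma, $g=1$ is due to Fano and Eisenbud--Harris, and $g=2,3$ are due to I. Petrakiev \cite{P}. For two distinct subspaces and $g=0$, see \cite{BSZ} and \cite{MZ}.\\
(2) We do not claim that the condition $|B|\ge2g+6$ is optimal, or that the bound for $P_B$ is sharp when $|B|<|A|$.
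\end{remark}

\section{Symmetric field extensions}

\noindent All fields have characteristic zero. For subspaces $X,X'$ of an algebra, $XX'$ is the span of the products. We call an extension $L/K$ of degree $d$ \textit{symmetric} if its normal closure has Galois group $S_d$. Such an extension has no proper intermediate field.

Let $\Gamma$ be the set of $K$-embeddings of $L$ in $\Kb$, so that $L\otimes\Kb=\Kb^{\Gamma}$. Given a partition $\Gamma=\Gamma_0\cup\Gamma_1$, let $K'$ be the fixed field of $S(\Gamma_0)\times S(\Gamma_1)$ in the normal closure. Then
\begin{equation}\label{eq:split}
L\otimes K'=L_0\times L_1,
\end{equation}
where $L_i/K'$ is symmetric of degree $|\Gamma_i|$.

The first lemma is the classical general position argument.

\begin{lemma}\label{lem:gp}
Let $L/K$ be symmetric of degree $d$, and let $X,X'\subset L$ be nonzero $K$-subspaces.
\begin{enumerate}
\item[(1)] For every $J\subset\Gamma$, the map $X\otimes\Kb\to\Kb^J$ has rank $\min\{\dim X,|J|\}$.
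\item[(2)] $\dim XX'\ge\min\{d,\dim X+\dim X'-1\}$. In particular, if $\dim X\ge2$ and $XX'\subset X'$, then $X'=L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By symmetry the rank depends only on $j=|J|$. If it is the same for $j$ and $j+1$, then an element vanishing on $j$ points vanishes on all of $\Gamma$, so the rank is $\dim X$.

(2) Take $J$ of size $\min\{d,\dim X+\dim X'-1\}$ and $q\in J$. Divide $J\setminus\{q\}$ into parts of sizes less than $\dim X$ and $\dim X'$. By (1), some product vanishes on both parts and not at $q$. So $XX'\otimes\Kb$ maps onto $\Kb^J$.
\end{proof}

For an alternating $K$-multilinear map $\kappa:X^{j-1}\to L$, consider the Koszul differential
\[
\partial\kappa(x_1,\ldots,x_j)=\sum_{i=1}^j(-1)^{i-1}x_i\,\kappa(x_1,\ldots,\widehat{x_i},\ldots,x_j).
\]

\begin{lemma}\label{lem:koszul}
Let $L/K$ be symmetric, and let $X,T\subset L$ be subspaces with $\dim X\ge\dim T+j$. If $\partial\kappa$ takes its values in $T$, then $\partial\kappa=0$. For $j=2$ this means that $\kappa$ is multiplication by an element of $L$.
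\end{lemma}

\begin{proof}
Extend scalars to $\Kb$. By Lemma \ref{lem:gp}.(1), $X\otimes\Kb$ has a basis dual to $\dim X$ points of $\Gamma$. Any $j$ vectors of this basis have at least $\dim X-j\ge\dim T$ common zeros. The value of $\partial\kappa$ on them vanishes at these points and lies in $T\otimes\Kb$, so it is zero by Lemma \ref{lem:gp}.(1). For $j=2$ we get $x\kappa(y)=y\kappa(x)$, which gives the last assertion.
\end{proof}

Symmetric extensions arise as follows. Let $X$ be a smooth projective curve over an algebraically closed field $k$. By a \textit{series} on $X$ we mean a space of sections of a line bundle, and its dimension is its dimension as a vector space.

Let $A$ be a base point free series of dimension $a\ge3$ and degree $d$ that maps $X$ birationally onto its image. Let $u$ be the combination of a basis of $A$ with indeterminate coefficients, and let $K$ be the field they generate over $k$. By Harris's monodromy theorem \cite[Ch.~III, \S1]{ACGH}, the divisor of $u$ is $\operatorname{Spec}L$ with $L/K$ symmetric of degree $d$. After trivializing its line bundle on this divisor, every series $B$ restricts to a $K$-subspace $\overline B\subset L$.

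\begin{lemma}\label{lem:section}
In this situation, let $b=\dim B$.
\begin{enumerate}
\item[(1)] $\dim\overline A=a-1$ and $\dim\overline A\,\overline B\le\dim AB-b$.
\item[(2)] If $b<a$, then $\dim\overline B=b$.
\item[(3)] If $b>a$, $d\ge a$, and $B$ is base point free and birational, then $\dim\overline B\ge a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of the restriction is $Ku$ on $A\otimes K$, and it contains $uB$ on $AB\otimes K$. This proves (1).

Let $J\subset\Gamma$ have $a-1$ elements. By Lemma \ref{lem:gp}.(1), $J$ determines $u$ up to a scalar. Comparing transcendence degrees, we see that $J$ consists of independent generic points of $X$. They impose $\min\{b,a-1\}$ conditions on $B$, which proves (2).

For (3), enlarge $J$ to a set of $b-1$ independent generic points. These lie on a generic divisor of $B$, any $b-1$ points of which impose independent conditions on $B$. Take $q\in\Gamma\setminus J$. If $q$ imposed no further condition after $J$, it would lie on that divisor, and $J\cup\{q\}$ would be a dependent set of $a\le b-1$ of its points.
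\end{proof}

\section{Subspaces with small product}

\noindent This section is devoted to the following inverse theorem.

\begin{theorem}\label{thm:curve}
Let $L/K$ be symmetric of degree $d$, let $g\ge0$, and let $A,B\subset L$ be subspaces of dimensions $a,b\ge2g+5$. Suppose that
\[
\dim AB\le a+b-1+g\quad\mbox{and}\quad d\ge a+b+2g+1 .
\]
Then $A\otimes\Kb$ and $B\otimes\Kb$ can be identified with base point free series on a smooth projective curve $Y$ over $\Kb$ in such a way that
\begin{enumerate}
\item[(1)] $Y$ has genus at most $g$, and the series have degrees at most $a+g-1$ and $b+g-1$;
\item[(2)] every relation $\sum\alpha_i\beta_i=0$ in $L$, with $\alpha_i\in A$ and $\beta_i\in B$, holds on $Y$;
\item[(3)] the image of $Y$ in $\PP^{a-1}\times\PP^{b-1}$ contains $a+b+2g+1$ points of $\Gamma$.
\end{enumerate}
\end{theorem}

\begin{notation}
(A) By (\ref{eq:split}) and Lemma \ref{lem:gp}.(1), we may pass to a factor and assume that $d=a+b+2g+1$. Choose a subspace $M\supset AB$ of dimension $a+b-1+g$. Its orthogonal complement $C$ for the trace form has dimension $g+2$.
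\smallskip

\noindent (B) Put $n=2g+3$ and apply (\ref{eq:split}) with $|\Gamma_1|=n$. We write $K$ again for the new ground field, and regard $A,B,M,C$ as subspaces of $L_0\times L_1$. These four spaces still satisfy the conclusion of Lemma \ref{lem:gp}.(1) on the whole of $\Gamma$.

We write $x=(x_0,x_1)$ and $\ep=(1,0)$, and identify $L_0$ and $L_1$ with the two ideals of $L_0\times L_1$. Then $A$ and $B$ project injectively into $L_0$ and surjectively onto $L_1$, and
\begin{equation}\label{eq:dims}
\dim(M\cap L_0)=a+b-g-4,\qquad\dim(M\cap L_1)=g+1 .
\end{equation}

\noindent (C) We are free to multiply $A$ and $B$ by units of $L_0\times L_1$, adjusting $M$ and $C$ accordingly.
\end{notation}

\begin{lemma}\label{lem:normalize}
After multiplication by units, we have
\[
A\cap B\cap L_0=K\ep\quad\mbox{and}\quad(A+B)\cap L_1=0 .
\]
\end{lemma}

\begin{proof}
For nonzero $u\in A\cap L_0$ and $v\in B\cap L_0$, let
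\[
Z=\{(\alpha,\beta)\in A\times B\mid\alpha v=\beta u\}.
\]
We claim that $u,v$ can be chosen so that each of the maps $(\alpha,\beta)\mapsto\alpha_1$ and $(\alpha,\beta)\mapsto\beta_1$ on $Z$ has kernel $K(u,v)$.

Both conditions are Zariski open and $K$ is infinite, so it is enough to satisfy each of them over $\Kb$. For the first, take $u$ with $a-1$ zeros and $v$ with no zero on $\Gamma_0$. If $\alpha v=\beta u$ and $\alpha_1=0$, then $\alpha$ vanishes at all zeros of $u$, so $\alpha=cu$ for a scalar $c$. Then $\beta-cv$ has $d-a+1\ge b$ zeros, and so $\beta=cv$. The second condition is symmetric.

Rescale so that $u=v=\ep$. Then $Z$ is defined by $\alpha_0=\beta_0$. Since $\ep A+\ep B\subset M\cap L_0$, (\ref{eq:dims}) gives $\dim Z\ge g+4$. By the claim, $\beta_1=\kappa(\alpha_1)$ on $Z$ for an injective linear map $\kappa$, defined on a subspace of $L_1$ of dimension at least $g+3$. For two elements of $Z$,
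\[
\alpha\beta'-\alpha'\beta=(0,\partial\kappa(\alpha_1,\alpha_1'))\in M\cap L_1 .
\]
By Lemma \ref{lem:koszul}, $\kappa$ is multiplication by some nonzero $\lambda\in L_1$. Replace $A$ by $(1,\lambda)A$. Then $\alpha_0=\beta_0$ implies $\alpha=\beta$, and both assertions follow.
\end{proof}

Call a pair $(W,V)$ of subspaces of $L_0\times L_1$ \textit{admissible} if
\begin{gather*}
\ep\in W\subset A\cap B,\qquad A+B\subset V,\qquad V\cap L_1=0,\\
WV\subset M,\qquad\dim W+\dim V=a+b .
\end{gather*}
The pair $(A\cap B,A+B)$ is admissible. From now on we fix an admissible pair with $w=\dim W$ minimal.

Since $V\cong\ep V\subset M\cap L_0$, we have
\begin{equation}\label{eq:w}
w\ge g+4 .
\end{equation}
The projection $W_1$ of $W$ to $L_1$ has dimension $w-1$. Put $R=V\cap L_0$. Then $V/R\cong L_1$, and $R\ne L_0$ by (\ref{eq:dims}).

\begin{proposition}\label{prop:closed}
\begin{enumerate}
\item[(1)] There is a linear map $\lambda:R\to L_1$ such that $\widetilde e=(e_0,\lambda(e))$ satisfies $\widetilde eW\subset V$ for all $e\in R$.
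\item[(2)] The orthogonal complement $T$ of $\lambda(R)$ for the trace form of $L_1$ has dimension at most $\dim W_1-3$.
\item[(3)] $WV=\ep V+fV$ for every $f\in W\setminus K\ep$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Fix $e\in R$ and let $W'=\{h\in W\mid eh\in\ep V\}$. The space $\ep V+eW$ lies in $M\cap L_0$ and has dimension $a+b-\dim W'$. Hence $\dim W'\ge g+4$.

For $h\in W'$ there is a unique $\kappa(h)\in L_1$ with $(e_0h_0,\kappa(h))\in V$. We have $\ep\in W'$ and $\kappa(\ep)=0$, so $\kappa(h)$ depends only on $h_1$. For $h,h'\in W'$,
\[
h\cdot(e_0h_0',\kappa(h'))-h'\cdot(e_0h_0,\kappa(h))=(0,\,h_1\kappa(h')-h_1'\kappa(h))
\]
lies in $M\cap L_1$. By Lemma \ref{lem:koszul}, $\kappa(h)=\lambda(e)h_1$ for a unique $\lambda(e)\in L_1$. Thus $\widetilde eW'\subset V$.

Consider the Dyson transform $(W',V+\widetilde eW)$. Its product lies in $WV$. If $x\in V$, $h\in W$ and $x+\widetilde eh\in L_1$, then $h\in W'$, so $x+\widetilde eh\in V\cap L_1=0$. Therefore $V+\widetilde eW$ meets $L_1$ trivially and has the same dimension as $\ep V+eW$. So the transform is admissible, and $W'=W$ by minimality. Uniqueness shows that $\lambda$ is linear.
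\smallskip

\noindent (2) We must show that $\dim\lambda(R)\ge n-w+4$. If $\lambda$ is injective, this follows from $\dim R=a+b-w-n$ and $a+b\ge2n+4$.

Otherwise let $R'=\ker\lambda\ne0$. By (1), $WR'\subset R$. By Lemma \ref{lem:gp}.(2), applied in $L_0$, $WR'\not\subset R'$. So there are $e\in R'$ and $h\in W$ with $\lambda(eh)\ne0$, and necessarily $h_1\ne0$. For $h'\in W$, the elements $\widetilde{eh}\,h'$ and $\widetilde{eh'}\,h$ of $V$ have the same first component, so they are equal. Hence
\[
\lambda(eh')=\frac{\lambda(eh)}{h_1}\,h_1' ,
\]
and $\dim\lambda(R)\ge w-1$. This suffices, because $2w\ge n+5$ by (\ref{eq:w}).
\smallskip

\noindent (3) Let $\xi$ be a linear form on $WV$ that vanishes on $\ep V$. For $e\in R$ and $h\in W$ we have $he=\ep\widetilde eh\in\ep V$. So $\xi(hx)$ depends only on $h_1$ and $x_1$, and
\[
\xi(hx)=\Tr(\kappa(h_1)x_1)\qquad(h\in W,\ x\in V)
\]
for a linear map $\kappa:W_1\to L_1$. Take $x=\widetilde eh'$. The symmetry of $\xi(\widetilde ehh')$ in $h$ and $h'$ shows that $\partial\kappa$ has values in $T$.

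By (2) and Lemma \ref{lem:koszul}, $\kappa$ is a multiplication. Hence $\xi(y)$ depends only on $y_1$ for $y\in WV$. This proves that $WV\cap L_0=\ep V$. Since $fV$ projects onto $L_1$, the assertion follows.
\end{proof}

Next we extend the multiplication $W\times V\to WV$ to a module structure. Fix $f\in W\setminus K\ep$ and a variable $z$. Let $E$ be the quotient of $K[z]\otimes V$ by the submodule generated by the elements
\[
ze-\widetilde ef\qquad(e\in R).
\]
Write $V=R\oplus V'$. The leading terms of the relations span $zK[z]\otimes R$, so
\begin{equation}\label{eq:basis}
E=R\oplus V'\oplus zV'\oplus z^2V'\oplus\cdots .
\end{equation}
Let $E_j=V+zV+\cdots+z^jV$. The map $x+zy\mapsto\ep x+fy$ from $E_1$ to $WV$ is well defined. It is injective by (\ref{eq:basis}) and surjective by Proposition \ref{prop:closed}.(3). We use it to identify $E_1$ with $WV$.

\begin{proposition}\label{prop:module}
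For $h\in W$, multiplication $V\to WV=E_1$ by $h$ extends to a $K[z]$-linear endomorphism $m_h$ of $E$. These endomorphisms commute, and $m_\ep=1$, $m_f=z$. The module $E$ is torsion free.
\end{proposition}

\begin{proof}
For $e\in R$ we have $m_h(e)=\widetilde eh\in V$ and $m_h(\widetilde ef)=z\cdot\widetilde eh$. So $m_h$ respects the relations. The formulas for $m_\ep$ and $m_f$ are clear.

The element $m_hm_{h'}e$ of $E_1$ corresponds to $\widetilde ehh'$, which is symmetric in $h$ and $h'$. Hence $[m_h,m_{h'}]$ kills $R$, and expanding gives
\begin{equation}\label{eq:cyclic}
[m_h,m_{h'}]m_{h''}e+[m_{h'},m_{h''}]m_he+[m_{h''},m_h]m_{h'}e=0 .
\end{equation}
Let $\xi$ be a linear form on $E$. There is an alternating map $\kappa:W_1\times W_1\to L_1$ with
\[
\xi([m_h,m_{h'}]x)=\Tr(\kappa(h_1,h_1')x_1)\qquad(x\in V).
\]
By (\ref{eq:cyclic}), $\partial\kappa$ has values in $T$. Proposition \ref{prop:closed}.(2) and Lemma \ref{lem:koszul} with $j=3$ give $\partial\kappa=0$. Since $m_f$ commutes with every $m_h$,
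\[
0=\partial\kappa(f_1,h_1,h_1')=f_1\kappa(h_1,h_1').
\]
So $\kappa=0$. Thus the commutators vanish on $V$, and hence on $E$.

By (\ref{eq:basis}), the torsion submodule lies in $R$. It is then a proper subspace of $L_0$ stable under $1$ and $f_0$, so it is zero by Lemma \ref{lem:gp}.(2).
\end{proof}

Let $S$ be the $K$-algebra generated by the $m_h$. Let $Y_0\subset\PP^{w-1}$ be the closure of $\operatorname{Spec}S$, with $W$ as the space of linear forms and $\ep=0$ as the hyperplane at infinity.

\begin{proposition}\label{prop:Y}
The scheme $Y_0$ is a geometrically integral curve of degree $n$ and arithmetic genus at most $g$, and $E$ has rank one on it. The evaluations of $W$ at the points of $\Gamma$ give $d$ distinct smooth points of $Y_0$, and $\Gamma_1$ is the divisor at infinity.
\end{proposition}

\begin{proof}
Let $O$ be the local ring of $K(z)$ at $z=\infty$, and consider $OV\subset E\otimes K(z)$. The relations give $R\subset z^{-1}OV$, so $OV=OV'$ by Nakayama's lemma. By (\ref{eq:basis}), $OV$ is free of rank $n$, and
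\begin{equation}\label{eq:fibre}
OV/z^{-1}OV\cong L_1 .
\end{equation}
The operator $m_h/z$ preserves $OV$ and acts on (\ref{eq:fibre}) as multiplication by $h_1/f_1$.

Choose $h$ with $h_1/f_1\notin K$. This element generates $L_1$, so the characteristic polynomial of $m_h/z$ is irreducible modulo $z^{-1}$. Thus $F=K(z)[m_h]$ is a field of degree $n$ over $K(z)$. It has a single place over $z=\infty$, unramified and with residue field $L_1$. The space $E\otimes K(z)$ is one-dimensional over $F$, so $S\subset F$ by Proposition \ref{prop:module}.

The elements of $S$ are integral over $K[z]$, since they act faithfully on the finite module $E$. The map $h\mapsto m_h$ is injective, since $m_h(\ep)=h$. Therefore $Y_0$ is a nondegenerate integral curve of degree $n$ with function field $F$, and it meets infinity in $\Gamma_1$.

The rules $x\mapsto x_0$ and $z\mapsto f_0$ define a nonzero map
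\begin{equation}\label{eq:ev}
\operatorname{ev}:E\to L_0\quad\mbox{with}\quad\operatorname{ev}(m_hy)=h_0\operatorname{ev}(y).
\end{equation}
Hence $m_h\mapsto h_0$ defines a homomorphism $S\to L_0$. It is onto because $L_0/K$ has no proper intermediate field. So $\Gamma_0$ embeds in $Y_0(\Kb)$.

The field of constants of $F$ embeds in $L_1$, so it is $K$ or $L_1$. In the second case, $Y_0$ would be geometrically a union of $n$ distinct lines, permuted transitively by $S(\Gamma_1)$. This group fixes $\Gamma_0$ pointwise, so every one of the lines would contain $\Gamma_0$, which is absurd. Thus $Y_0$ is geometrically integral.

By (\ref{eq:w}), $n<2(w-1)$. Castelnuovo's bound \cite{H} then gives
\[
p_a(Y_0)\le n-(w-1)\le g .
\]
In particular, $Y_0$ has at most $g$ singular points. The Galois orbits $\Gamma_0$ and $\Gamma_1$ have more than $g$ elements, so they consist of smooth points.
\end{proof}

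\noindent{\bf Proof of Theorem \ref{thm:curve}.}
Extend scalars to $\Kb$. Let $Y$ be the normalization of $Y_0$, let $\cc$ be the conductor divisor, and let $H=\Gamma_1$. The degree of $\cc$ is at most twice the difference between $p_a(Y_0)$ and the genus of $Y$ \cite[Ch.~IV, no.~11]{Se}. Hence
\begin{equation}\label{eq:negative}
\deg\omega_Y(\cc-H)\le2g-2-n<0 .
\end{equation}

Let $\cL$ be the line bundle on $Y$ generated by $V$ inside the generic fibre of $E$. By (\ref{eq:fibre}) and (\ref{eq:ev}), we can trivialize $\cL$ and $\mathcal O_Y(H)$ along $\Gamma$ so that the sections in $V\subset H^0(\cL)$, $W\subset H^0(\mathcal O_Y(H))$ and $WV\subset H^0(\cL(H))$ take their original values on $\Gamma$. In particular, $A$ and $B$ are series on $Y$ with no base point in $\Gamma$. They are birational, since they contain the sections $m_h(\ep)=h$ for $h\in W$.

We now place $C$ on $Y$. Over $Y\setminus H$, the sections of $\cL(-\cc)$ form the product of the conductor ideal with $E$, so they lie in $E$. An element of $E_j\setminus E_{j-1}$ has a pole of order $j$ at some point of $H$. Therefore
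\[
H^0(\cL(H-\cc))\subset E_1=WV\subset M .
\]
For any line bundle $\mathcal N$, Serre duality shows that the images of $H^0(\mathcal N)$ and $H^0(\omega_Y(\Gamma)\otimes\mathcal N^{-1})$ in $\Kb^\Gamma$ are orthogonal complements. So $C$ lifts to a $(g+2)$-dimensional series
\[
C'\subset H^0(\omega_Y(\Gamma+\cc-H)\otimes\cL^{-1}).
\]
By (\ref{eq:negative}), restriction to $\Gamma$ is injective on $BC'$. The image is $BC$, which is orthogonal to $A$. Thus
\[
\dim BC'\le d-a=b+2g+1 .
\]

Remove the base points of $A$ and $B$, and let $d_A$ and $d_B$ be the resulting degrees. Apply Lemma \ref{lem:section}.(1),(2) and Lemma \ref{lem:gp}.(2) to a generic divisor of $B$ and the series $C'$. This gives
\[
b+2g+1\ge\dim BC'\ge(g+2)+\min\{d_B,\,b+g\}.
\]
Hence $d_B\le b+g-1$, and in the same way $d_A\le a+g-1$. This proves (1) and (3).

Finally, a relation as in (2) defines a section of a line bundle of degree $d_A+d_B\le d-3$ that vanishes at the $d$ points of $\Gamma$. That section is zero. \qed

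\section{Proof of Theorem \ref{thm:main}}

\noindent We first prove the geometric form of the theorem. Let $A$ and $B$ be base point free birational series of dimensions $a$ and $b$ on a smooth complex projective curve $X$. The kernel of $A\otimes B\to AB$ is a space of bilinear forms. We denote its zero set by
\[
Z(A,B)\subset\PP^{a-1}\times\PP^{b-1}.
\]
It contains the image of $X$. Here we put $\delta=1$ if $A$ and $B$ are the same series, and $\delta=0$ otherwise.

\begin{theorem}\label{thm:series}
Suppose that $g\ge0$, $a\ge b\ge2g+6$ and
\[
\dim AB\le a+2b-2-\delta+g .
\]
If the image of $X$ is an irreducible component of $Z(A,B)$, then
\[
\deg A<a+b-\delta+2g\quad\mbox{and}\quad\deg B<2b-\delta+2g .
\]
\end{theorem}

\begin{proof}
If $a=b$, we may assume that $\deg A\ge\deg B$, and then the first inequality implies the second. So there are two cases to exclude. In each we check the hypotheses of Theorem \ref{thm:curve}.

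Suppose that $\deg A\ge a+b-\delta+2g$, and restrict to a generic divisor of $A$. We claim that $\dim\overline B=b-\delta$. For $a>b$ this is Lemma \ref{lem:section}.(2). For $a=b$, the assumption on the degrees shows that a member of $B$ containing the generic member of $A$ is equal to it. This happens exactly when $A=B$. By Lemma \ref{lem:section}.(1),
\[
\dim\overline A\,\overline B\le(a-1)+(b-\delta)-1+g .
\]
Also $\deg A\ge(a-1)+(b-\delta)+2g+1$. So Theorem \ref{thm:curve} applies.

Suppose instead that $a>b$ and $\deg B\ge2b+2g$, and restrict to a generic divisor of $B$. By Lemma \ref{lem:section}, $\dim\overline B=b-1$ and $a'=\dim\overline A\ge b$. With $g'=g+b-a'\le g$, we have
\[
\dim\overline A\,\overline B\le2b-2+g=a'+(b-1)-1+g' .
\]
Lemma \ref{lem:gp}.(2) shows that $g'\ge0$. Also
\[
\deg B\ge2b+g+g'=a'+(b-1)+2g'+1 .
\]
So Theorem \ref{thm:curve} applies with $g'$ in place of $g$.

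In both cases we obtain an irreducible curve in $Z(A,B)_{\Kb}$. It lies in the generic hyperplane of one factor, so it is different from the image of $X$. It passes through a point of $\Gamma$, which lies over the generic point of $X$. This is impossible if the image of $X$ is a component of $Z(A,B)$, because its generic point then lies on no other component.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:main}.}
After translation and division, we may assume that $\min A=\min B=0$ and $\gcd(A\cup B)=1$. Suppose that $q=\gcd A>1$. Then $\alpha=0$ and the indicator function $\beta$ of $B\cap q\Z$ form a homomorphism with $\beta$ nonconstant, contrary to the hypothesis. So $\gcd A=1$, and likewise $\gcd B=1$.

The monomials $t^x$ $(x\in A)$ and $t^y$ $(y\in B)$ therefore span base point free birational series on $\PP^1$, of degrees $\max A$ and $\max B$. Their product has dimension $|A+B|$, and $Z(A,B)$ is defined by the equations
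\[
\xi_x\eta_y=\xi_{x'}\eta_{y'}\qquad(x+y=x'+y').
\]
Its intersection with the coordinate torus is a closed subgroup. The one-parameter subgroups of this group are the homomorphisms of $(A,B)$ modulo constants, so it has dimension one. Hence the image of $\PP^1$ is a component of $Z(A,B)$. Theorem \ref{thm:series} gives the stated bounds for $P_A=[0,\max A]$ and $P_B=[0,\max B]$. \qed
\medskip

\noindent{\bf Proof of Corollary \ref{cor:split}.}
The hypothesis gives $g<|B|/3-2$, and so $|B|\ge2g+6$. If $(A,B)$ is one-dimensional, apply Theorem \ref{thm:main}.

Otherwise the graphs $A',B'\subset\Z^2$ of some homomorphism have a sumset that is not contained in a line. This sumset projects bijectively onto $A+B$. We use the following consequence of the main theorem of \cite{GS} (the case $s=3$): if $|A'|\ge|B'|\ge11$ and
\[
|A'+B'|<|A'|+\tfrac73|B'|-5,
\]
then there is a direction in which each of $A'$ and $B'$ is covered by two lines.

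Thus some nonzero linear form takes at most two values on each of the sets, and two values on at least one of them. Let $A_1$ and $B_1$ correspond to its least values. The form separates the three sets in the statement. \qed

\begin{example}\label{ex:sharp}
(1) For $a>b\ge2g+6$, let
\[
A=[0,a-3]\cup\{a+g-1,\ a+b+2g-1\},\qquad B=[0,b-2]\cup\{b+g\}.
\]
With $\ell=a+b+2g-1$, we have
\[
A+B=[0,a+b+g-3]\cup[\ell,\ell+b-2]\cup\{\ell+b+g\},
\]
which has $a+2b-2+g$ elements.

A homomorphism is affine with a common slope on the two intervals. Both $a+g-1$ and $b+g$ lie in the sum of these intervals, and $\ell+0=(a+g-1)+(b+g)$. So the pair is one-dimensional. The shortest progression containing $A$ has $a+b+2g$ terms.
\smallskip

\noindent (2) For $k\ge2g+6$, Freiman's example
\[
A=B=[0,k-3]\cup\{k-1+g,\ 2(k-1+g)\}
\]
is one-dimensional by the same argument. It has $|A+A|=3k-3+g$, and the shortest progression containing it has $2k-1+2g$ terms.
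\end{example}

\begin{thebibliography}{ACGH}

\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \textit{Geometry of Algebraic Curves, I}, Springer, 1985.

\bibitem[BSZ]{BSZ} C. Bachoc, O. Serra and G. Z\'emor, \textit{An analogue of Vosper's theorem for extension fields}, Math. Proc. Cambridge Philos. Soc. 163 (2017), 423--452.

\bibitem[CZ]{CZ} A. Couvreur and G. Z\'emor, \textit{Freiman's $3k-4$ theorem for function fields}, arXiv:2408.00183.

\bibitem[F]{F} G. A. Freiman, \textit{Foundations of a Structural Theory of Set Addition}, Amer. Math. Soc., 1973.

\bibitem[G]{G} D. J. Grynkiewicz, \textit{The $3k-4$ theorem modulo a prime: high density for $A+B$}, arXiv:2402.15028.

\bibitem[GS]{GS} D. J. Grynkiewicz and O. Serra, \textit{Properties of two-dimensional sets with small sumset}, J. Combin. Theory Ser. A 117 (2010), 164--188.

\bibitem[H]{H} J. Harris, \textit{Curves in Projective Space}, with the collaboration of D. Eisenbud, Presses de l'Universit\'e de Montr\'eal, 1982.

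\bibitem[HLX]{HLX} X.-D. Hou, K. H. Leung and Q. Xiang, \textit{A generalization of an addition theorem of Kneser}, J. Number Theory 97 (2002), 1--9.

\bibitem[J]{J} R. Jin, \textit{Freiman's inverse problem with small doubling property}, Adv. Math. 216 (2007), 711--752.

\bibitem[LS]{LS} V. F. Lev and P. Y. Smeliansky, \textit{On addition of two distinct sets of integers}, Acta Arith. 70 (1995), 85--91.

\bibitem[MZ]{MZ} D. Mirandola and G. Z\'emor, \textit{Critical pairs for the product Singleton bound}, IEEE Trans. Inform. Theory 61 (2015), 4928--4937.

\bibitem[P]{P} I. Petrakiev, \textit{A step in Castelnuovo theory via Gr\"obner bases}, arXiv:math/0604517.

\bibitem[Se]{Se} J.-P. Serre, \textit{Algebraic Groups and Class Fields}, Springer, 1988.

\bibitem[St]{St} Y. Stanchescu, \textit{On addition of two distinct sets of integers}, Acta Arith. 75 (1996), 191--194.

\end{thebibliography}

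\end{document}
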